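# Global testing beyond the Gaussian linear model: a dimension-free equivalence theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sharp detection boundaries are known mostly for Gaussian observations, and they have been carried over to other models one case at a time. We prove a theorem that makes this transfer automatic. Consider $n$ independent observations from any family satisfying Lindeberg's condition, and the Gaussian shift with the same covariance kernel. Every test in either experiment is matched by a test in the other whose power function is uniformly close, at the cost of a factor $1+o(1)$ in sample size. Nothing is assumed about the dimension, smoothness or sparsity of the parameter set, and the result holds where Le Cam's equivalence fails. It extends to decision problems with $m$ actions, for a range of $m$ that we show to be exact. We then turn to regression with weak effects. With a fixed design, a regular generalized linear model has the same power functions as the Gaussian linear model with that design. With a random design and arbitrary covariance, global testing reduces to the Gaussian linear model with the population Gram matrix, together with the responses taken alone. Detection boundaries, constants included, follow for all alternatives at once.

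## 1. Introduction

### 1.1. The Gaussian linear model

The problem of deciding whether a response depends on any of $p$ covariates is best understood in the model
$$
\mathbf y=\mathbf X\beta+\mathbf z,\qquad \mathbf z\sim\mathcal N(0,\mathbf I), \tag{1.1}
$$
where the global null is $\beta=0$. The risk of a test is the sum of its two error probabilities, the second taken in the worst case or averaged over a prior. A sequence of tests is *powerful* if its risk tends to 0, and *powerless* if its risk is at least $1-o(1)$.

Suppose that $\mathbf X$ has orthonormal columns and that $\beta$ has $S=p^{1-\alpha}$ nonzero entries of size $A$. For $\alpha\le 1/2$, the critical order of $A^2S$ is $\sqrt p$, and the analysis of variance attains it. For $\alpha>1/2$, the critical amplitude is $\sqrt{2\rho^*(\alpha)\log p}$, where
$$
\rho^*(\alpha)=\begin{cases}\alpha-1/2,&1/2<\alpha<3/4,\\ (1-\sqrt{1-\alpha})^2,&3/4\le\alpha<1,\end{cases}
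$$
and the higher criticism attains it (Ingster, 1997; Donoho and Jin, 2004). Arias-Castro, Candès and Plan (2011), cited below as ACP, showed that this boundary persists when the columns are weakly correlated, and called for a general theory.

### 1.2. Other responses and random designs

The data that motivate these results rarely follow (1.1). Responses are binary or counts, noise is not normal, and the design is often random. It is natural to expect (1.1) to describe such problems anyway, once the amplitude is rescaled by the Fisher information.

The usual justification is that the score vector is nearly normal and nearly sufficient. Neither property can be counted on when $p$ exceeds $n$. Sharp boundaries have therefore been derived anew, by delicate likelihood calculations, for each combination of model and alternative.

### 1.3. This paper

We compare the models themselves. Let $P_\theta=(1+u_\theta)P$, $\theta\in\Theta$, be any family of probability measures with $u_\theta\in L^2(P)$. Write $\mathcal P_n$ for the experiment of $n$ independent draws from $P_\theta$. Write $\mathcal G_t$ for the Gaussian shift in which one observes
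$$
Y=\sqrt t\,u_\theta+W, \tag{1.2}
$$
where $W$ is white noise on $L^2(P)$. The latter depends on the family only through the kernel $\langle u_\theta,u_{\theta'}\rangle$. Here are three settings that fit this framework.

- *Genetics.* An observation consists of a discrete genotype vector and a disease status, linked by a logistic model.
- *Compressive sensing.* An observation consists of a random sensing vector and a noisy measurement, possibly quantized to one bit.
- *Goodness of fit.* The $P_\theta$ are densities near a given one, with no smoothness assumed, and (1.2) is the white noise model.

For two experiments $\mathcal E,\mathcal F$ with the same parameter set, the $m$-deficiency (Torgersen, 1991) is
$$
\delta_m(\mathcal E,\mathcal F)=\sup_{T}\,\inf_{T'}\,\sup_{\theta}\ d_{\rm TV}\big(\mathrm{law}_\theta(T'),\mathrm{law}_\theta(T)\big).
$$
Here $T$ and $T'$ range over randomized rules with values in $\{1,\dots,m\}$, based on $\mathcal F$ and on $\mathcal E$ respectively. A small $\delta_2(\mathcal E,\mathcal F)$ means that every power function available in $\mathcal F$ is available in $\mathcal E$, up to a small uniform error. This covers simple and composite hypotheses, Bayes and minimax risks, and adaptation to unknown sparsity.

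For a global null $\theta=0$, we also use the one-sided version
$$
\delta^\circ(\mathcal E,\mathcal F)=\sup_T\,\inf_{T'}\,\max\Big\{0,\ \mathbb E_0T'-\mathbb E_0T,\ \sup_{\theta\ne0}(\mathbb E_\theta T-\mathbb E_\theta T')\Big\}.
$$
It asks that $T'$ match the level of $T$ and its power against every alternative. Both quantities obey the triangle inequality, and $\delta^\circ\le\delta_2$.

### 1.4. Prior work

In the Gaussian setting, results for correlated observations include those of Hall and Jin (2010), ACP, and Kotekal and Gao (2021). Ingster, Tsybakov and Verzelen (2010) found the sharp boundary for Gaussian noise and a design with independent standard normal entries. Mukherjee, Pillai and Lin (2015) treated binary regression with sparse binary designs. Ma, Cai and Li (2021) obtained the sup-norm separation rate in logistic regression, for sparsity below $\sqrt n$ by logarithmic factors. They left Euclidean separation and the dense regime open.

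General Gaussian approximations come from Le Cam's theory (Le Cam, 1986), which asks that all decision problems be matched. Equivalence in this sense holds for smooth function classes (Brown and Low, 1996; Nussbaum, 1996; Grama and Nussbaum, 1998), and fails for rougher ones (Brown and Zhang, 1998). There have been signs that testing is more robust. Ray and Schmidt-Hieber (2019) observed this for tests between two densities. Kania, Manole, Wasserman and Balakrishnan (2025) found equal rates in the two models for a tolerant testing problem.

A third line of work concerns universality in the noise channel. Korada and Montanari (2011) and Krzakala, Xu and Zdeborová (2016) compare free energies by Lindeberg's method. Their errors are additive and typically diverge, whereas a detection problem depends on the bounded part of the log-likelihood ratio. Kunisky (2024) proves universality, in terms of the Fisher information, for second-moment bounds on functions of low coordinate degree.

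### 1.5. Our contributions

1. Under Lindeberg's condition, $\mathcal P_n$ lies between $\mathcal G_{(1-\eta)n}$ and $\mathcal G_{(1+\eta)n}$ for every testing problem, with an error that does not involve the size of $\Theta$ (Theorem 2). If the $u_\theta$ are of size $\varepsilon$, the same holds for $m$ actions when $\varepsilon\log m\to0$. This range is exact (Proposition 1).
2. For densities that are only bounded above and below, the comparison holds up to a constant factor in sample size (Theorem 1).
3. For any fixed design, a regular generalized linear model is equivalent for testing to (1.1), provided the fourth powers of the linear predictors have a vanishing sum. This condition cannot be relaxed to boundedness (Theorem 3).
4. For a random design with any covariance, global testing reduces to (1.1) with the population Gram matrix, together with the responses taken alone (Theorem 4).

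The main idea is to smooth the Bayes risk so that a sample point and a Gaussian observation reduce it at rates that agree up to a *factor* close to 1. The discrepancy can then be paid for in sample size, and it does not accumulate.

Several ingredients are borrowed. For two actions and the crudest smoothing, the comparison is essentially the $\chi^2$ comparison behind the "less noisy" order (Makur and Polyanskiy, 2018; Polyanskiy and Wu, 2020). Soft maxima are standard in Lindeberg arguments (Chatterjee, 2005; Chernozhukov, Chetverikov and Kato, 2013), and the interpolation follows the pattern of Kahane (1985). The proof of Theorem 4 uses an identity familiar from stochastic localization (Eldan, 2013), and averages over a small perturbation as in Montanari (2008).

### 1.6. Organization of the paper

Section 2 treats bounded likelihood ratios. Section 3 contains the main theorem and shows that it is sharp. Section 4 concerns regression, and Section 5 derives explicit boundaries for some special designs. Section 6 is a short discussion. All proofs are in the Appendix.

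### 1.7. Notation

For a family $\mu=(\mu_\theta)$ in a Hilbert space, $\mathcal G_t[\mu]$ is the experiment of observing $\sqrt t\,\mu_\theta$ in white noise. Thus $\mathcal G_t=\mathcal G_t[u]$. The product $\mathcal E\otimes\mathcal F$ consists of independent observations from both experiments. For a probability measure $\nu$ on $\Theta$, we put $\nu(\mu)=\int\mu_\theta\,d\nu$. Tensors carry the Hilbert–Schmidt norm. The constant $C$ may change from line to line. It is absolute in Sections 2 and 3, and in Section 4 it depends only on the response family and the moment bounds.

## 2. Bounded likelihood ratios

The comparison is cleanest when the sample size is random. Let $\widetilde{\mathcal P}_t$ consist of a Poisson($t$) number of draws from $P_\theta$. Fix a decision problem with $m$ actions and a bounded nonnegative loss. Let $R$ denote either its minimax risk or its Bayes risk under a finitely supported prior.

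**Theorem 1.** *Suppose that $e^{-b}\le 1+u_\theta\le e^b$ for all $\theta$. Let $M\ge1$ and $\lambda=e^{9Mb}$. Then for every $t>0$,*
$$
m^{-1/M}R(\mathcal G_{\lambda t})\ \le\ R(\widetilde{\mathcal P}_t)\ \le\ m^{1/M}R(\mathcal G_{t/\lambda}).
$$

With $M=1$, this says that every testing problem about densities bounded away from zero and infinity has the same sample complexity as in white noise, up to a constant factor. The null may be composite, so tolerant testing is included. Since the bounds are multiplicative, they are also informative when the risk is exponentially small.

When $b$ is small, we may take $1\ll M\ll 1/b$. Both $\lambda$ and $2^{1/M}$ are then close to 1, which leads to the sharp result of the next section.

## 3. General models

### 3.1. Upper bound on the deficiency

Define the Lindeberg quantity
$$
\Lambda_n(\varepsilon)=n\,\sup_\theta\int(|u_\theta|-\varepsilon)_+^2\,dP .
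$$

**Theorem 2.** *For all $n\ge1$, $m\ge2$, $\varepsilon>0$ and $\eta\in(0,1)$,*
$$
\max\big\{\delta_m(\mathcal P_n,\mathcal G_{(1-\eta)n}),\ \delta_m(\mathcal G_{(1+\eta)n},\mathcal P_n)\big\}
\le C\Big(\frac{\varepsilon\log m}{\eta}+\sqrt{\Lambda_n(\varepsilon)}+\frac1{\eta^2n}\Big).
$$
*In particular, let the model vary with $n$, and suppose that $\Lambda_n(\varepsilon)\to0$ for every $\varepsilon>0$. Then for fixed $m$, both deficiencies tend to 0 for some $\eta_n\to0$.*

The hypothesis is the one classically used to prove that a single log-likelihood ratio is asymptotically normal. Here it suffices for arbitrary mixtures. It does not require $n\|u_\theta\|^2$ to be bounded, and in sparse problems this quantity is typically a power of $n$.

It follows that a sharp threshold in either experiment is a sharp threshold in the other, with the same constant. If the Gaussian risk has a limit that is unaffected by a relative change $o(1)$ in $n$, then the risk in $\mathcal P_n$ has the same limit.

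The theorem also covers estimation of a bounded real functional. Rounding an estimator to $n^{O(1)}$ values gives a rule with $\log m=O(\log n)$. Its whole distribution can therefore be reproduced when $\Lambda_n(\varepsilon_n)\to0$ for some $\varepsilon_n=o(1/\log n)$.

Note that the drift in (1.2) is linear in the density, whereas Nussbaum (1996) uses its square root. The choice matters for rough densities. A density taking the values $1\pm\varepsilon$ on sufficiently many randomly assigned cells cannot be told from the uniform one with $n$ draws. In the square-root model, it is detected as soon as $n\varepsilon^4\to\infty$.

### 3.2. Lower bound on the deficiency

The restriction on the number of actions cannot be weakened.

**Proposition 1.** *There are constants $\eta,c>0$ and a sequence of models with $n\to\infty$, $|u_\theta|=\varepsilon\to0$ and $\varepsilon\log m\to1$, for which $\delta_m(\mathcal G_{(1+\eta)n},\mathcal P_n)\ge c$.*

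In particular, the hypotheses of Theorem 2 do not imply equivalence in Le Cam's sense, even with the slack $\eta$.

## 4. Regression

Let $(Q_\tau)_{\tau\in\mathbb R}$ be a family of response distributions, and suppose that the response has law $Q_{\mathbf x^T\beta}$ given the covariate vector $\mathbf x$. For $\kappa\ge4$, we call the family *$\kappa$-regular* if the following conditions hold on some interval $[-\tau_0,\tau_0]$.

- The densities $q_\tau=dQ_\tau/dQ_0$ exist, and $\tau\mapsto q_\tau$ is twice continuously differentiable as a map into $L^\kappa(Q_0)$.
- The score $s=q_0'$ has Fisher information $J=\int s^2\,dQ_0>0$.

The normal, logistic, probit and Poisson models are $\kappa$-regular for every $\kappa$, as is the location model with Student noise.

### 4.1. Fixed designs

Let $\mathbf X$ be any $n\times p$ matrix, and let $\Theta\subset\mathbb R^p$ be any set containing the null and alternative values of $\beta$. Write $\mathcal E$ for the experiment with independent responses $y_i\sim Q_{(\mathbf X\beta)_i}$. Write $\mathcal N_c$ for the Gaussian linear model $\mathbf y=\sqrt{cJ}\,\mathbf X\beta+\mathbf z$.

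**Theorem 3.** *Suppose that the family is 4-regular, and put $\omega=\sup_{\beta\in\Theta}\sum_i(\mathbf X\beta)_i^4$. Then for every $\eta\in(0,1)$,*
$$
\max\big\{\delta_2(\mathcal E,\mathcal N_{1-\eta}),\ \delta_2(\mathcal N_{1+\eta},\mathcal E)\big\}\le C\,\omega^{1/5}/\eta .
$$

There is no condition on $p$, on the correlations between columns, or on the signs and support of $\beta$. Comparisons of nested models are included, as long as the nuisance coefficients also lie in $\Theta$.

The requirement $\omega\to0$ cannot be relaxed to $\omega=O(1)$. Take $\mathbf X=\mathbf I_n$, and let $\beta$ be uniform on $\{\pm n^{-1/4}\}^n$, so that $\omega=1$. In the logistic model the responses are independent fair coins, as under the null. In (1.1), the chi-square test has nontrivial power.

### 4.2. Random designs

Now let $\mathcal R_n$ consist of $n$ independent pairs $(\mathbf x,y)$, with $\mathbf x=\mathbf B\xi$. Here $\mathbf B$ is any known matrix. The coordinates of $\xi$ are independent, with known laws, mean 0, variance 1, and uniformly bounded $\kappa$th absolute moments. Thus $\Sigma=\mathbf B\mathbf B^T$ is an arbitrary covariance matrix. Let $\Theta$ contain 0, and put $h^2=\sup_{\beta\in\Theta}\beta^T\Sigma\beta$.

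We compare $\mathcal R_n$ with the product of two simpler experiments.

- $\mathcal L_t$ is the Gaussian linear model (1.1) with a *fixed* design whose Gram matrix is $tJ\Sigma$.
- $\mathcal Y_t$ consists of $\lfloor t\rfloor$ independent responses, observed without their covariates.

**Theorem 4.** *Suppose that the family is $\kappa$-regular and that $nh^\kappa\to0$ as $n\to\infty$. Put $\mathcal M_t=\mathcal L_t\otimes\mathcal Y_t$. Then for every fixed $\eta\in(0,1)$,*
$$
\delta^\circ(\mathcal R_n,\mathcal M_{(1-\eta)n})\to0
\qquad\text{and}\qquad
\delta^\circ(\mathcal M_{(1+\eta)n},\mathcal R_n)\to0 .
$$
*One may replace $\mathcal M_t$ by $\mathcal L_t$ if $nh^4\to0$, or if the marginal law of the response does not depend on $\beta$.*

For the standard families, and covariates with all moments bounded, it is enough that $h\le n^{-c}$ for some $c>0$. The dimension, the covariance and the alternatives are otherwise unrestricted.

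The theorem says that the randomness of the design has a single effect on global testing: the signal may show in the marginal law of the response. In the normal linear model it inflates the variance of $y$. This accounts for the term $n^{-1/4}$ in the separation rate of Ingster, Tsybakov and Verzelen (2010).

## 5. Some special designs

We first return to the designs of ACP. A correlation matrix belongs to their class $\mathcal S_p(\gamma,\Delta)$ if its off-diagonal entries are at most $1-1/\log p$ in absolute value, and each row has at most $\Delta$ entries exceeding $\gamma$ in absolute value.

**Corollary 1.** *Let $S=p^{1-\alpha}$ with $\alpha\in(1/2,1)$. Suppose that $\mathbf X^T\mathbf X\in\mathcal S_p(\gamma,\Delta)$, with $\Delta=p^{o(1)}$ and $\gamma S(\log p)^4\to0$. Suppose also that the entries of $\mathbf X$ are $O(n^{-1/2})$ and that $S\log p=o(\sqrt n)$. Let $\beta$ be uniform among vectors with $S$ nonzero entries equal to $\pm\sqrt{2r\log p/J}$. Then, for every 4-regular family, all tests are powerless if $r<\rho^*(\alpha)$, and a powerful test exists if $r>\rho^*(\alpha)$.*

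For random designs we can allow worst-case supports and signs, and in the binary case far more nonzero coefficients.

**Corollary 2.** *In the setting of Section 4.2, let $\mathbf B=\mathbf I_p$ and $S=p^{1-\alpha}$, with $n,p\to\infty$. Let the alternative consist of all vectors with $S$ nonzero entries equal to $\pm A/\sqrt{nJ}$. Assume one of the following.*

1. *The family is 4-regular, the covariates have bounded fourth moments, and $SA^2=o(\sqrt n)$.*
2. *The model is logistic or probit with no intercept, the covariates are symmetric with each moment uniformly bounded, and $SA^2\le n^{1-c}$ for some $c>0$.*

*If $\alpha\le1/2$, all tests are powerless when $A^2S/\sqrt p\to0$, and a powerful test exists when $A^2S/\sqrt p\to\infty$. If $\alpha\in(1/2,1)$ and $A=\sqrt{2r\log p}$, all tests are powerless when $r<\rho^*(\alpha)$, and a powerful test exists when $r>\rho^*(\alpha)$.*

Other Gaussian results transfer in the same way. For example, consider Euclidean separation and the dense regime in logistic regression, the two questions left open by Ma, Cai and Li (2021). For a standard normal design and $\|\beta\|\le n^{-c}$, Theorem 4 reduces both to the sequence model, where they were answered by Collier, Comminges and Tsybakov (2017).

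## 6. Discussion

Our results reduce testing under weak effects to a Gaussian problem. They do not compute the Gaussian boundary for a given design. They also show that a matching test exists without providing a fast algorithm for it. It would be useful to know when an efficient Gaussian test has an efficient counterpart.

Theorems 2 and 3 allow composite nulls, but Theorem 4 does not. With a random design and an unknown intercept or variance, we expect the factor $\mathcal Y_t$ to lose its value. We have not proved a general statement of this kind.

## Appendix: Proofs

### A.1. Reduction to Bayes risks

Fix a finitely supported prior $\pi$ and a loss $\ell(\theta,a)\in[0,1]$, where $1\le a\le m$. Let $L_\theta$ be the likelihoods of an experiment relative to a reference probability, with expectation $\mathbb E$. The Bayes risk is
$$
R=\mathbb E\min_a Z_a,\qquad Z_a=\sum_\theta\pi_\theta\,\ell(\theta,a)L_\theta .
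$$
The next lemma is classical (Le Cam, 1986; Torgersen, 1991).

**Lemma 1.** *For dominated experiments, the following hold.*

(a) *$\delta_m(\mathcal E,\mathcal F)=\sup_{\pi,\ell}[R(\mathcal E)-R(\mathcal F)]$. The minimax risk is the supremum of the Bayes risks.*

(b) *$\delta^\circ(\mathcal E,\mathcal F)$ is at most the same supremum restricted to the 0–1 loss for the global null, that is, to $Z=(\pi_0L_0,\ \sum_{\theta\neq0}\pi_\theta L_\theta)$.*

(c) *$\delta_m(\mathcal E\otimes\mathcal H,\mathcal F\otimes\mathcal H)\le\delta_m(\mathcal E,\mathcal F)$ for every $\mathcal H$.*

*Proof.* The rules $T'$ form a convex weak\* compact set, on which $\mathbb P_\theta(T'\in D)$ is affine and continuous. Fix $T$, and apply the minimax theorem to the payoffs $\mathbb P_\theta(T'\in D)-\mathbb P_\theta(T\in D)$, indexed by pairs $(\theta,D)$. A finite mixture of such pairs defines a prior and a loss $\ell(\theta,a)=\mathbb P(a\in D\mid\theta)$. This proves "$\le$" in (a), and the reverse inequality is immediate. The same argument gives the statement about minimax risks. For (b), use only $D=\{\text{reject}\}$ at $\theta=0$ and $D=\{\text{accept}\}$ elsewhere. For (c), condition on the observation from $\mathcal H$ and apply (a) to the posterior. ∎

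We may therefore take $\Theta$ finite in the comparisons below. Except when using (b), we may also take $\ell>0$, by approximation.

### A.2. A smoothed risk

For $M\ge1$, put
$$
\Phi(Z)=\Big(\sum_aZ_a^{-M}\Big)^{-1/M},\qquad w_a=\big(\Phi(Z)/Z_a\big)^M,\qquad V=\mathbb E\,\Phi(Z).
$$
The function $\Phi$ is increasing and homogeneous of degree 1, and we extend it by 0 to the boundary of the orthant. The weights $w_a$ sum to 1. Since $m^{-1/M}\min_aZ_a\le\Phi(Z)\le\min_aZ_a$, we have
$$
m^{-1/M}R\le V\le R,\qquad\text{and hence}\qquad 0\le R-V\le(\log m)/M. \tag{A.1}
$$
For $v\in[-1,\infty)^m$, with products taken coordinatewise, define
$$
\Gamma(v)=1+\sum_aw_av_a-\frac{\Phi(Z(1+v))}{\Phi(Z)},\qquad
K(v)=\frac{M+1}4\sum_{a,a'}w_aw_{a'}|v_a-v_{a'}|^2 .
$$
The definition of $K$ also makes sense for Hilbert-valued $v_a$.

**Lemma 2.** *We have $\Gamma\ge0$. If $e^{-b}\le1+v_a\le e^b$ for all $a$, then*
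$$
e^{-9Mb}K(v)\le\Gamma(v)\le e^{9Mb}K(v).
$$

*Proof.* Let $F(r)=\Phi(Z(1+rv))$, and let $w_a(r)$ be the weights at $Z(1+rv)$. Differentiation gives $F'(0)=\Phi(Z)\sum_aw_av_a$ and
$$
F''(r)=-\frac{M+1}2\,F(r)\sum_{a,a'}\frac{w_a(r)\,w_{a'}(r)\,(v_a-v_{a'})^2}{(1+rv_a)^2(1+rv_{a'})^2}.
$$
Thus $\Phi$ is concave, $\Gamma\ge0$, and $F''(0)=-2\Phi(Z)K(v)$.

For $r\in[0,1]$, each $1+rv_a$ lies in $[e^{-b},e^b]$. By monotonicity and homogeneity, so does $F(r)/F(0)$. Hence $w_a(r)/w_a(0)\in[e^{-2Mb},e^{2Mb}]$. Each term of $F''(r)$ is therefore within a factor $e^{(4M+5)b}\le e^{9Mb}$ of its value at $r=0$. The claim follows from $\Phi(Z)\Gamma(v)=-\int_0^1(1-r)F''(r)\,dr$. ∎

Let $\nu_a$ be the random probability measure on $\Theta$ proportional to $\pi_\theta\ell(\theta,a)L_\theta$, and write $\nu(\mu)=(\nu_a(\mu))_a$. We record how $V$ responds to additional data.

An independent observation $x$ with density $1+u_\theta$ relative to $P$ multiplies $Z_a$ by $1+\nu_a(u(x))$. Since $\int u_\theta\,dP=0$, it lowers $V$ by
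$$
\mathbb E\Big[\Phi(Z)\int\Gamma\big(\nu(u(x))\big)\,dP(x)\Big]. \tag{A.2}
$$

If the experiment has a factor $\mathcal G_t[\mu]$, its likelihood is $\exp(\langle\mu_\theta,W_t\rangle-t\|\mu_\theta\|^2/2)$ for a Brownian motion $W_t$. Then $dZ_a=Z_a\langle\nu_a(\mu),dW_t\rangle$. Itô's formula and the expression for $F''(0)$ give
$$
\partial_tV=-\mathbb E\big[\Phi(Z)\,K(\nu(\mu))\big]. \tag{A.3}
$$
In the uses below, $\Theta$ is finite, the likelihoods have moments of all orders, and $\Phi(Z)\le Z_1$. So the stochastic integrals are martingales, and the derivatives are continuous in the time parameters.

### A.3. Proof of Theorem 1

Let $V(t_1,t_2)$ be the smoothed risk of $\widetilde{\mathcal P}_{t_1}\otimes\mathcal G_{t_2}$. New sample points arrive at rate 1, so $-\partial_1V$ equals (A.2). By (A.3),
$$
-\partial_2V=\mathbb E\Big[\Phi(Z)\int K\big(\nu(u(x))\big)\,dP(x)\Big].
$$
Each $1+\nu_a(u(x))$ is an average of numbers in $[e^{-b},e^b]$. Lemma 2 therefore gives, at every $(t_1,t_2)$,
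$$
\lambda\,\partial_2V\le\partial_1V\le\lambda^{-1}\partial_2V .
$$
It follows that $r\mapsto V(t-r,\lambda r)$ is nonincreasing and $r\mapsto V(t-r,r/\lambda)$ is nondecreasing on $[0,t]$. Thus
$$
V(0,\lambda t)\le V(t,0)\le V(0,t/\lambda).
$$
Now apply (A.1). The minimax statement follows by taking the supremum over priors. ∎

### A.4. Proof of Theorem 2

Put $M=\eta/(144\varepsilon)$. We may assume $M\ge1$, since otherwise the bound is trivial.

Clip $u_\theta$ to $[-\varepsilon,\varepsilon]$ and subtract the mean, obtaining $\tilde u_\theta$. Then $|\tilde u_\theta|\le2\varepsilon\le1/2$ and $n\|u_\theta-\tilde u_\theta\|^2\le\Lambda_n(\varepsilon)$. Moreover,
$$
\int\big(\sqrt{1+u_\theta}-\sqrt{1+\tilde u_\theta}\big)^2dP\le2\|u_\theta-\tilde u_\theta\|^2 .
$$
Replacing $u$ by $\tilde u$ thus moves each law in $\mathcal P_n$, and in $\mathcal G_t$ for $t\le2n$, by at most $\sqrt{2\Lambda_n(\varepsilon)}$ in total variation.

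For the clipped family, Theorem 1 applies with $b=4\varepsilon$ and $\lambda=e^{\eta/4}\le1+\eta/3$. Note that $\lambda(1+\eta/2)\le1+\eta$ and $(1-\eta/2)/\lambda\ge1-\eta$. Since Bayes risks decrease with $t$ and are at most 1, we get
$$
R(\mathcal G_{(1+\eta)n})\le R(\widetilde{\mathcal P}_{(1+\eta/2)n})+\frac{\log m}M,\qquad
R(\widetilde{\mathcal P}_{(1-\eta/2)n})\le R(\mathcal G_{(1-\eta)n})+\frac{\log m}M .
$$
By Chebyshev's inequality, the first Poisson sample size is at least $n$, and the second is at most $n$, each except with probability $6/(\eta^2n)$. Hence
$$
R(\widetilde{\mathcal P}_{(1+\eta/2)n})-\frac6{\eta^2n}\le R(\mathcal P_n)\le R(\widetilde{\mathcal P}_{(1-\eta/2)n})+\frac6{\eta^2n}.
$$
Lemma 1(a) gives the stated bound. The last assertion follows by letting $\varepsilon$ and $\eta$ tend to 0 slowly, with $\varepsilon/\eta\to0$. ∎

### A.5. Proof of Proposition 1

Let $k\to\infty$, $\varepsilon=1/k$ and $N=\lceil e^k\rceil$. Let $P$ be uniform on $\{1,\dots,N\}\times\{\pm1\}$. For $\sigma$ uniform on $\{\pm1\}^N$, put $u_\sigma(j,e)=\varepsilon e\sigma_j$. The $m=2N$ actions are the pairs $(j,e)$, with loss $1\{e\ne\sigma_j\}$.

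In both the Poisson and the Gaussian experiment, the posterior is a product measure. The Bayes risk is the expectation of $(1+\exp\max_j|l_j|)^{-1}$, where $l_j$ is the posterior log-odds of $\sigma_j$.

In $\widetilde{\mathcal P}_{kN}$, we have $|l_j|\ge2\varepsilon|D_j|$, where $D_j$ is the difference of the counts at $(j,1)$ and $(j,-1)$. The variables $\sigma_jD_j$ are independent. Each stochastically dominates a difference of two independent Poisson($k/2$) variables. By Cramér's theorem, this difference exceeds $xk$ with probability $e^{-k(I(x)+o(1))}$, where
$$
I(x)=\sup_y\,(xy-\cosh y+1)<x^2/2\qquad(x>0).
$$
Choose $x>\sqrt2$ with $I(x)<1$. Then $\max_j|l_j|\ge2x$ with probability tending to 1. For $n=\lceil(1+\eta)kN\rceil$, it follows that $R(\mathcal P_n)\le(1+e^{2x})^{-1}+o(1)$.

In $\mathcal G_{(1+\eta)n}$, we have $l_j=2\mu(\mu\sigma_j+z_j)$, where the $z_j$ are independent standard normal and $\mu^2\sim(1+\eta)^2/k$. Thus $\max_j|l_j|\to2\sqrt2(1+\eta)$ in probability. Choose $\eta$ with $\sqrt2(1+\eta)<x$, and apply Lemma 1(a). ∎

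### A.6. Proof of Theorem 3

The normal family is regular. It is therefore enough to take two 4-regular families with informations $J^*\ge(1+\eta)J$, and to show that $\delta_2(\mathcal E^*,\mathcal E)\le C\omega^{1/5}/\eta$.

Put $\varepsilon=\omega^{1/5}$, and define $M$ and $\lambda$ by $\lambda=e^{18M\varepsilon}=(1+\eta)^{1/4}$. We may assume that $\varepsilon/\eta$ is small. Then $M\ge1$, $M\varepsilon\le1$, and all the predictors $\tau_i=(\mathbf X\beta)_i$ lie in $[-\tau_0,\tau_0]$.

If $\|v\|_\infty\le\varepsilon$, Lemma 2 applies with $b=2\varepsilon$. Otherwise $\Gamma(v)\le1+\|v\|_\infty$ and $K(v)\le M\|v\|_\infty^2$, and both are at most $2\varepsilon^{-4}\|v\|_\infty^4$. Hence for all $v$,
$$
\lambda^{-1}K(v)-2\varepsilon^{-4}\|v\|_\infty^4\le\Gamma(v)\le\lambda K(v)+2\varepsilon^{-4}\|v\|_\infty^4 . \tag{A.4}
$$

Fix $i$. Compute $Z$ and $\nu_a$ from the responses of $\mathcal E^*$ with index below $i$ and those of $\mathcal E$ with index above $i$. Put $\Omega_i=\sum_a\nu_a(\tau_i^4)$.

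Adding the $i$th response of $\mathcal E$ corresponds to $v_a(y)=\nu_a(q_{\tau_i}(y)-1)$. By regularity and Jensen's inequality,
$$
\int\|v\|_\infty^4\,dQ_0\le C\Omega_i,\qquad\int\big(v_a-\nu_a(\tau_i)s\big)^2dQ_0\le C\Omega_i .
$$
Since $(\int K\,dQ_0)^{1/2}$ is a seminorm, the second bound gives
$$
\Big|\Big(\int K(v)\,dQ_0\Big)^{1/2}-\big(J\,K(\nu(\tau_i))\big)^{1/2}\Big|\le(CM\Omega_i)^{1/2}.
$$
We square this using $(x+y)^2\le\lambda x^2+\lambda y^2/(\lambda-1)$ and $\lambda-1\ge18M\varepsilon$. Together with (A.4), this yields
$$
\lambda^{-2}J\,K(\nu(\tau_i))-C\varepsilon^{-4}\Omega_i\le\int\Gamma(v)\,dQ_0\le\lambda^2J\,K(\nu(\tau_i))+C\varepsilon^{-4}\Omega_i .
$$

The same bounds hold for the $i$th response of $\mathcal E^*$, with $J^*$ in place of $J$, and $\lambda^{-2}J^*\ge\lambda^2J$. By (A.2), replacing the $i$th response of $\mathcal E$ by that of $\mathcal E^*$ raises $V$ by at most $C\varepsilon^{-4}\,\mathbb E[\Phi(Z)\Omega_i]$.

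Since $\Phi(Z)\le Z_a$ and each likelihood has mean 1,
$$
\mathbb E[\Phi(Z)\Omega_i]\le\sum_a\mathbb E[Z_a\nu_a(\tau_i^4)]\le2\sum_\beta\pi_\beta(\mathbf X\beta)_i^4 .
$$
Summing over $i$ gives $V(\mathcal E^*)\le V(\mathcal E)+C\omega\varepsilon^{-4}$. By (A.1),
$$
R(\mathcal E^*)-R(\mathcal E)\le C\omega\varepsilon^{-4}+(\log2)/M\le C\omega^{1/5}/\eta,
$$
and Lemma 1(a) concludes. ∎

### A.7. Proof of Theorem 4

Theorem 2 leads to a Gaussian shift that is nonlinear in $\beta$. The following lemma removes the nonlinear part.

**Lemma 3.** *Let $\mu,\mu',g$ be Hilbert-valued families with $\mu_0=\mu_0'=0$ and $\|g_\theta\|\le\zeta$. Suppose that for every finitely supported probability measure $\nu$,*
$$
\|\nu(\mu')\|\le\|\nu(\mu)\|+\|\nu(\mu\otimes g)\| .
$$
*Then for every Gaussian shift $\mathcal H$, every $t>0$ and every $\eta\in(0,1)$,*
$$
\delta^\circ\big(\mathcal G_{(1+\eta)t}[\mu]\otimes\mathcal H,\ \mathcal G_t[\mu']\otimes\mathcal H\big)\le C\zeta/\eta .
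$$

*Proof.* We may assume $0<\zeta\le\eta/8$. Put $M=\eta/\zeta$. We use Lemma 1(b), with $0<\pi_0<1$ and with the null as reference. Thus $Z=(\pi_0,Z_1)$, where $Z_1=\sum_{\theta\ne0}\pi_\theta L_\theta$. Let $\nu$ now denote the posterior under the alternative.

Let $V(t_1,t_2)$ be the smoothed risk of $\mathcal G_{t_1}[\mu]\otimes\mathcal G_{t_2}[\mu']\otimes\mathcal H$. By (A.3),
$$
\partial_1V=-\mathbb E\big[\Psi\|\nu(\mu)\|^2\big],\qquad\partial_2V=-\mathbb E\big[\Psi\|\nu(\mu')\|^2\big],
$$
where $\Psi=\frac{M+1}2w_0w_1\Phi(Z)\le MZ_1$.

Write $\nu(\mu\otimes g)=\nu(\mu)\otimes\nu(g)+\mathrm{Cov}_\nu(\mu,g)$. The hypothesis gives $\|\nu(\mu')\|\le(1+\zeta)\|\nu(\mu)\|+\|\mathrm{Cov}_\nu(\mu,g)\|$. Therefore
$$
\|\nu(\mu')\|^2\le(1+\eta/2)\|\nu(\mu)\|^2+(9/\eta)\|\mathrm{Cov}_\nu(\mu,g)\|^2 .
$$

The last term is the derivative of a bounded function. Indeed, let $H(t_1,t_2)=\mathbb E[Z_1\|\nu(g)\|^2]$, so that $0\le H\le\zeta^2$. Itô's formula applied to $\|N\|^2/Z_1$, with $N=\sum_{\theta\ne0}\pi_\theta L_\theta g_\theta$, gives
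$$
\partial_1H=\mathbb E\big[Z_1\|\mathrm{Cov}_\nu(\mu,g)\|^2\big].
$$
Combining the last three displays, we obtain
$$
(1+\eta/2)\,\partial_1V-\partial_2V\le(9M/\eta)\,\partial_1H .
$$

Integrate this along the segment $r\mapsto(x+(1+\eta/2)r,\ t-r)$, $0\le r\le t$. Then average over $x\in[0,\eta t/2]$. For each $r$, the average of $\partial_1H$ is at most $2\zeta^2/(\eta t)$. Since $V$ is nonincreasing in $t_1$, we conclude that
$$
V((1+\eta)t,0)\le V(0,t)+18M\zeta^2/\eta^2 .
$$
The lemma follows from (A.1) and the choice of $M$. ∎

We now prove the theorem. Put $\theta=\mathbf B^T\beta$, so that $\mathbf x^T\beta=\xi^T\theta$ and $\|\theta\|\le h$. The response depends on $\xi$ only through $\mathbf x$, so we may suppose that $\xi$ is observed. By Rosenthal's inequality, $\mathbb E|\xi^T\theta|^\kappa\le Ch^\kappa$.

*Step 1: reduction to a Gaussian shift.* Let $\chi$ be a smooth function with values in $[-\tau_0,\tau_0]$ and bounded derivatives, equal to the identity on $[-\tau_0/2,\tau_0/2]$. Replace $Q_\tau$ by $Q_{\chi(\tau)}$. This changes the law of up to $2n$ observations by $O(nh^\kappa)=o(1)$ in total variation. We may thus assume that $q_\tau'$ and $q_\tau''$ are bounded in $L^\kappa(Q_0)$ for all $\tau$.

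Let $P$ be the null law of $(\xi,y)$, and put
$$
u_\theta=q_{\xi^T\theta}(y)-1,\qquad\bar u_\theta=\mathbb E_\xi u_\theta,\qquad u^\circ_\theta=u_\theta-\bar u_\theta .
$$
The marginal density of the response is $1+\bar u_\theta$. Both $u_\theta$ and $\bar u_\theta$ have $L^\kappa$ norm at most $Ch$. Their Lindeberg quantities are therefore at most $Cnh^\kappa\varepsilon^{2-\kappa}$, which tends to 0.

By Theorem 2 and Lemma 1(c), we may replace $\mathcal R_n$ by $\mathcal G_n[u]$ and $\mathcal Y_n$ by $\mathcal G_n[\bar u]$, at the cost of an arbitrarily small relative change in $n$. The families $\bar u$ and $u^\circ$ lie in orthogonal subspaces, so $\mathcal G_t[u]=\mathcal G_t[u^\circ]\otimes\mathcal G_t[\bar u]$. Also, $\mathcal L_t=\mathcal G_t[\sqrt J\theta]$. It remains to compare $u^\circ$ with $\sqrt J\theta$ in both directions, in the presence of $\mathcal H=\mathcal G_t[\bar u]$.

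We use the following expansion twice. Let $\xi^{(j)}$ be $\xi$ with $\xi_j$ replaced by an independent copy $\xi_j'$. If $\psi$ is a Hilbert-valued function with $\|\psi''\|\le C$, then
$$
\psi(\xi^T\theta)-\psi(\xi^T\theta-\xi_j\theta_j)=\theta_j\big[\xi_j\,\psi'(\xi^{(j)T}\theta)+e_{\theta,j}\big], \tag{A.5}
$$
where $\|e_{\theta,j}\|\le C|\theta_j|\,|\xi_j|\,(|\xi_j|+|\xi_j'|)$. Note that $\xi^{(j)}$ has the law of $\xi$ and is independent of $\xi_j$.

*Step 2: the linear model dominates.* Take $\psi(\tau)=q_\tau-1-\tau s\in L^2(Q_0)$, so that $\psi(0)=\psi'(0)=0$. For a finitely supported $\nu$, put $F=\nu(\psi(\xi^T\theta))$. Then
$$
\nu(u^\circ)=\big(\xi^T\nu(\theta)\big)s+F-\mathbb E_\xi F .
$$
The first term has norm $\sqrt J\|\nu(\theta)\|$.

The Efron–Stein inequality states that $\|F-\mathbb E_\xi F\|^2\le\sum_j\|F-F_j\|^2$ whenever $F_j$ does not depend on $\xi_j$. Let $F_j$ be $F$ evaluated at $\xi_j=0$. By (A.5), with norms taken in $L^2$ of all the variables,
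$$
\|F-\mathbb E_\xi F\|^2\le2\sum_j\big\|\nu\big(\theta_j\psi'(\xi^T\theta)\big)\big\|^2+2\sum_j\|\nu(\theta_je_{\theta,j})\|^2\le\|\nu(\theta\otimes g)\|^2 ,
$$
where $g_\theta=\sqrt2\,(\psi'(\xi^T\theta),e_{\theta,1},e_{\theta,2},\dots)$.

We have $\|\psi'(\xi^T\theta)\|\le Ch$, and $\|e_{\theta,j}\|\le C|\theta_j|$ by the fourth moment bound. Hence $\|g_\theta\|\le Ch$. Lemma 3 applies with $\mu=\sqrt J\theta$, $\mu'=u^\circ$ and $\zeta=O(h)$.

*Step 3: the regression dominates.* The functions $\xi_js(y)/\sqrt J$ are orthonormal. Projecting onto them shows that $\mathcal G_t[u^\circ]$ contains the experiment $\mathcal G_t[\sqrt J\tilde\theta]$, where
$$
\tilde\theta_j=\mathbb E[\xi_j\,\psi(\xi^T\theta)],\qquad\text{now with }\psi(\tau)=\langle s,q_\tau\rangle/J .
$$
Here $\psi'(0)=1$. Multiplying (A.5) by $\xi_j$ and taking expectations gives $\tilde\theta_j=\theta_j(c_\theta+c_{\theta,j})$, where
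$$
c_\theta=\mathbb E\,\psi'(\xi^T\theta)=1+O(h),\qquad|c_{\theta,j}|\le C|\theta_j| .
$$
For small $h$, we may invert this as $\theta_j=\tilde\theta_j(1+d_\theta+d_{\theta,j})$, with $d_\theta=1/c_\theta-1=O(h)$ and $|d_{\theta,j}|\le C|\theta_j|$. Consequently
$$
\|\nu(\theta)-\nu(\tilde\theta)\|\le\|\nu(\tilde\theta\otimes\tilde g)\|,\qquad\tilde g_\theta=\sqrt2\,(d_\theta,d_{\theta,1},d_{\theta,2},\dots),
$$
and $\|\tilde g_\theta\|\le Ch$. Lemma 3 applies with $\mu=\sqrt J\tilde\theta$, $\mu'=\sqrt J\theta$ and $\zeta=O(h)$.

Since $h\to0$, both limits in the theorem follow from the triangle inequality, using slack $\eta/10$ in each comparison.

Finally, $\mathbb E\,\xi^T\theta=0$ gives $\|\bar u_\theta\|\le Ch^2$. If $nh^4\to0$, the law of up to $2n$ responses is therefore within $o(1)$ of its null law in total variation, uniformly in $\beta$. In that case, as when the marginal law does not depend on $\beta$, the factor $\mathcal Y_t$ can be dropped. ∎

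### A.8. Proofs of the corollaries

*Corollary 1.* Because the signs are independent, the prior mean of $\sum_i(\mathbf X\beta)_i^4$ is $O(S^2(\log p)^2/n)=o(1)$. By Markov's inequality, there is a set $\Theta$ of prior probability $1-o(1)$ on which $\omega\to0$. Add the point 0 to $\Theta$, and apply Theorem 3 with $\eta$ so small that $(1\pm\eta)r$ lie on the same side of $\rho^*(\alpha)$ as $r$.

Theorems 2 and 3 of ACP state the conclusion for the Gaussian model under this prior. The latter requires $\gamma^2S(\log p)^3\to0$ and $\gamma^3\le p^{5\alpha-4+o(1)}$. Both follow from our condition on $\gamma$, since $\alpha>1/2$. ∎

*Corollary 2.* Here $h^2=SA^2/(nJ)$. In case 1, $nh^4\to0$. In case 2, $nh^\kappa\to0$ for large $\kappa$, and by symmetry the response is a fair coin for every $\beta$. In both cases, Theorem 4 reduces the problem to an orthogonal Gaussian design with amplitude $\sqrt{1\pm\eta}\,A$.

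For that design, the conclusions hold in the worst-case sense. They are Proposition 1 of ACP together with the chi-square test when $\alpha\le1/2$, and Theorem 1 of ACP when $\alpha>1/2$. ∎
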